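# The average analytic rank of elliptic curves is bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the average analytic rank of elliptic curves over $\mathbb Q$, ordered by height, is bounded, and that the proportion of analytic rank at least $R$ decays exponentially in $R$. We also prove a zero-density estimate of Selberg's type for this family. The main input is a mean value theorem for Dirichlet polynomials modelled on $1/L(s,E)$ whose length exceeds the square root of the conductor.

## 1. Introduction

For $X\ge3$ put $A=X^{1/3}$ and $B=X^{1/2}$. Let $\mathcal E(X)$ be the set of curves
$$E:\ y^2=f(x)=x^3+ax+b,\qquad a,b\in\mathbb Z,\quad |a|\le A,\quad |b|\le B,$$
such that $\Delta=4a^3+27b^2\neq0$ and no prime satisfies both $p^4\mid a$ and $p^6\mid b$. Then $\#\mathcal E(X)\asymp X^{5/6}$, and each curve has conductor $O(X)$. Normalize $L(s,E)$ to have centre $1/2$, and let $r(E)$ be its order of vanishing there.

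### Previous results

Young [Y1] studied the low-lying zeros of elliptic curve $L$-functions in order to gain insight into ranks. The known passage from zeros to ranks in this family uses the Generalized Riemann Hypothesis (GRH). Under GRH, the average of $r(E)$ is asymptotically at most $2.3$ by Brumer [Br], $2$ by Heath-Brown [HB1], and $25/14$ by Young [Y2]; see also [BZ]. The tail bounds of [HB1] and the recent moment bounds of Phillips and Sharma [PS] also assume GRH.

Unconditionally, Bhargava and Shankar [BS] bounded the average *algebraic* rank by $0.885$. Converse theorems show that a majority of curves have $r(E)\le1$ (see [BSZ], and [OA2] for a recently announced general converse theorem). These results say nothing about the analytic rank of the remaining curves.

Average analytic ranks have been bounded unconditionally in other families. Kowalski and Michel [KM] treated newforms of prime level, and the preprint [OA1] treats quadratic twists of a fixed curve. Young [Y2, §3.1] asked for such a bound in the family of all elliptic curves. To my knowledge, the best one available was $O(\log X)$, which holds for each curve separately.

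### New results

**Theorem 1.** *There are absolute constants $c,C>0$ such that for all $X\ge3$ and $R\ge0$,*
$$\#\{E\in\mathcal E(X): r(E)\ge R\}\le Ce^{-cR}\,\#\mathcal E(X).$$
*In particular, the average of $r(E)$ and all its moments are bounded independently of $X$.*

Let $N_E(\sigma,I)$ count, with multiplicity, the zeros $\beta+i\gamma$ of $L(s,E)$ with $\beta\ge\sigma$ and $\gamma\in I$.

**Theorem 2.** *There is an absolute $c>0$ such that, for $1/2\le\sigma\le1$ and every interval $I\subset[-X^c,X^c]$ of length at least $1/\log X$,*
$$\frac1{\#\mathcal E(X)}\sum_{E\in\mathcal E(X)}N_E(\sigma,I)\ll X^{-c(\sigma-1/2)}\,|I|\log X.$$

Thus for fixed $\varepsilon>0$, all but a power-saving proportion of the curves have no zero with $\beta\ge1/2+\varepsilon$ and $|\gamma|\le X^{c\varepsilon/2}$. Theorem 1 also shows that if analytic ranks $0$ and $1$ each have density $1/2$, then the average analytic rank tends to $1/2$. I have not computed the constants, and the resulting bound for the average is far larger than the conditional $25/14$.

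### Method

The method of Selberg [Se] and [KM] needs a mollified second moment of $L(s,E)$, and hence mean squares of Dirichlet polynomials longer than $X^{1/2}$. Young [Y3] evaluated such mean squares up to length $X^{5/18-\varepsilon}$.

We estimate no moment of $L(s,E)$. Instead we use the singular series of $y^2=f(x)$. For $F\in\mathbb Z[x]$ and odd $q\geq 1$, define
$$c_F(q)=\frac{\bar\epsilon_q}{q}\sum_{k,x\bmod q}\Big(\frac kq\Big)e\Big(\frac{kF(x)}q\Big)=q^{-3/2}\sum_{k\bmod q}^{*}\ \sum_{x,y\bmod q}e\Big(\frac{k(F(x)-y^2)}q\Big),\tag{1}$$
where $e(t)=e^{2\pi it}$, and $\epsilon_q=1$ or $i$ according as $q\equiv1$ or $3\pmod4$. This function is multiplicative, and $|c_F(q)|\le q$. For $p\ge5$, the number $-c_f(p)$ is the $p$-th coefficient of $L(s,E)$. So $\sum c_f(n)n^{-s}$ resembles $1/L(s,E)$.

**Theorem 3.** *There is an absolute $\delta>0$ with the following property. Let $|\lambda_d|\le1$, with $\lambda_d=0$ for $d>X^\delta$. Let $V$ be smooth on $[1/2,\infty)$, vanish for $x\ge X^{1/2+\delta}$, and satisfy $x^\nu V^{(\nu)}(x)\ll_\nu X^{\delta\nu}$ for all $\nu\ge0$. For $n\ge1$ put*
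$$\xi(n)=1_{(n,6)=1}V(n)\sum_{d\mid n}\lambda_d.$$
*Then*
$$\sum_{|a|\le A}\sum_{|b|\le B}\Big|\sum_n\frac{\xi(n)c_f(n)}{\sqrt n}\Big|^2\ll AB\Big(\sum_n\frac{|\xi(n)|^2}n+X^{-\delta}\Big).$$

In §2 we enlarge the family, by positivity, until the mean square satisfies an exact identity. Its phase $h^3/(k^2n_1n_2)$ goes back to [Y2], and treating pairs of fractions as matrices is reminiscent of [BI].

This phase is homogeneous of degree one in $(h,n_1,n_2)$. Its Fourier transform is therefore supported on a single congruence, $l^3\equiv27m_1m_2\pmod{k^2}$. Counting solutions reaches length $X^{1/2-\varepsilon}$, and cancellation in the symbol $(l/k)$ goes past $X^{1/2}$ (§§3–4).

In §5 we recover $L$ from these polynomials by a finite geometric series, as in Heath-Brown's identity [HB2], together with the maximum principle.

### Quoted results

We use modularity [BCDT], textbook facts from [IK] and [St], and the following two estimates.

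* **Duke–Friedlander–Iwaniec** ([DFI]; see also [BC, (1.1)]). For an integer $h\ne0$ and arbitrary coefficients,
$$\sum_{\substack{m\le M,\ n\le N\\(m,n)=1}}\alpha_m\beta_n\,e\Big(\frac{h\bar m}n\Big)\ll\|\alpha\|_2\|\beta\|_2(|h|+MN)^{3/8}(M+N)^{11/48+\varepsilon}.\tag{2}$$
* **Burgess** ([IK, Ch. 12]). The sum of a primitive character modulo $q>1$ over $N$ consecutive integers is $O(N^{1/2}q^{3/16+\varepsilon})$.

Throughout, $X$ is large, and auxiliary notation is local to each section.

## 2. An identity for the mean square

Fix a Schwartz function $w\ge0$ on $\mathbb R^2$ with $w\ge1$ on $[-1,1]^2$, such that $\hat w(\zeta)=\int w(u)e(u\cdot\zeta)\,du$ is supported in $[-1,1]^2$.

Given integers $g\ge1$, $0\le r<g$, $F_0$ and $F_1$, define $a,b$ by $f(r)=g^2F_0$ and $f'(r)=gF_1$. Put
$$F(x)=g^{-2}f(gx+r)=gx^3+3rx^2+F_1x+F_0,$$
$$\mathcal S=\sum_{g,r,F_0,F_1}w\Big(\frac aA,\frac bB\Big)\Big|\sum_q\frac{\xi(gq)c_F(q)}{\sqrt q}\Big|^2.$$
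The terms with $g=1$ majorize the sum in Theorem 3, so it suffices to bound $\mathcal S$.

For $k\ne0$, let $k'$ be the positive odd part of $k$. The *class* of $k$ consists of its sign, the parity of $v_2(k)$, and $k'\bmod4$. By quadratic reciprocity,
$$\bar\epsilon_n\Big(\frac kn\Big)=\sigma_k(n)\Big(\frac n{k'}\Big)\qquad(n>0\text{ odd}),$$
where $\sigma_k(n)$ has modulus one and depends only on the class of $k$ and on $n\bmod8$.

For $x\bmod k$ and a unit $y\bmod k$, let
$$\Lambda_{x,y}=\{(h,n_1,n_2)\in\mathbb Z^3:h\equiv xn_1,\ n_2\equiv yn_1\pmod k\}=\mathbb Z(x,1,y)+k\mathbb Z^3.$$
This lattice has index $k^2$. Consider the following conditions on $\mathbf m=(l,m_1,m_2)\in\mathbb Z^3$:
$$\begin{gathered}ly\equiv3x^2,\qquad m_1y\equiv m_2y^2\equiv x^3\pmod k,\\ x^3-lxy+m_1y+m_2y^2\equiv0\pmod{k^2}.\end{gathered}\tag{3}$$
The first line makes both partial derivatives of the cubic vanish modulo $k$. Hence (3) depends only on $x,y\bmod k$.

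One solution is $(3x^2\bar y,\,x^3\bar y,\,x^3\bar y^2)$, where $y\bar y\equiv1\pmod{k^2}$. Testing on generators shows that the solutions of (3) are exactly the vectors that define the same character
$$\psi_{x,y}(h,n_1,n_2)=e\big((-lh+m_1n_1+m_2n_2)/k^2\big)$$
of $\Lambda_{x,y}$ as this one does.

**Lemma 4.** *We have*
$$\frac{\mathcal S}{AB}=\sum_n\frac{|\xi(n)|^2}n\Big(\hat w(0)+O\Big(\frac{n^{1/2+\varepsilon}}A\Big)\Big)+\mathcal T,$$
*where, with $v=(h,n_1,n_2)$ and $n_1,n_2>0$,*
$$\mathcal T=\sum_{k\ne0}\sum_{x\bmod k}\sum^*_{y\bmod k}\Big(\frac y{k'}\Big)\sum_{v\in\Lambda_{x,y}}\frac{\xi(n_1)\overline{\xi(n_2)}\sigma_k(n_1n_2)}{(n_1n_2)^{3/2}}\,\psi_{x,y}(v)\,e\Big(\frac{h^3}{k^2n_1n_2}\Big)\hat w\Big(\frac{Ah}{n_1n_2},\frac{Bk}{n_1n_2}\Big).$$

*Proof.* Open the square using the first formula in (1), with variables $q_i,k_i,x_i$ for $i=1,2$. Put $n_i=gq_i$, $t_i=gx_i+r$ and $z=x_1-x_2$. The phase is $k_1F(x_1)/q_1-k_2F(x_2)/q_2$.

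Poisson summation in $F_0$ replaces that sum by an integral and lets $(k_1,k_2)$ run over $\mathbb Z^2/\mathbb Z(q_1,q_2)$, with $(k_i,q_i)=1$. Put
$$s_1=k_1q_2,\qquad s_2=k_2q_1,\qquad k=s_1-s_2.$$
Note that $(q_1q_2)^{-3/2}\,dF_0\,dF_1=(n_1n_2)^{-3/2}\,da\,db$.

*The terms $k=0$.* Here $q_1=q_2=q$, $k_1=k_2$ and $n_1=n_2=n$. Apply Poisson summation in $F_1$, with frequency $\nu$. As $0\le z<q$ and $\nu$ vary, $h=k_1z-\nu q$ runs once over $\mathbb Z$. The integral over $a,b$ gives $AB\,\hat w(Ah/n,0)$, and the remaining phase is
$$\frac{3ht_2^2}n+\frac{3k_1z^2t_2+k_1gz^3}q\pmod1.$$
The sum over $t_2\bmod n$ equals $n$ if $h=0$. Otherwise it is a Gauss sum of modulus at most $\sqrt{n\,(3h,n)}$. Since $|h|\le n/A$ and $\sum_{q\mid n}\varphi(q)=n$, we obtain the first term of the lemma.

*The terms $k\ne0$: the lattice.* Choose the representative $(k_1,k_2)$ with both entries positive and with $k_1$ coprime to $k$. Then $k_2$ is also coprime to $k$. Put $y\equiv k_2\bar k_1\pmod{k^2}$. The vectors $(k_1,k_2)$ and $(q_1,q_2)$ form a basis of
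$$\Gamma_y=\{u\in\mathbb Z^2:u_2\equiv yu_1\pmod k\}.$$

Conversely, let $y$ be a unit modulo $k$ and let $(n_1,n_2)\in\Gamma_y$. Write it uniquely as $g(q_1,q_2)$ with $g\geq1$ and $(q_1,q_2)$ primitive in $\Gamma_y$. Completing to a basis of determinant $k$ determines $(k_1,k_2)$ modulo $(q_1,q_2)$. Moreover $(k_i,q_i)=1$, because $\Gamma_y$ projects onto $\mathbb Z$ in each coordinate. So we may sum over $k$, $y\bmod k$ and $(n_1,n_2)\in\Gamma_y$.

*The symbol.* We claim that
$$\bar\epsilon_{q_1}\epsilon_{q_2}\Big(\frac{k_1}{q_1}\Big)\Big(\frac{k_2}{q_2}\Big)=\sigma_k(q_1q_2)\Big(\frac y{k'}\Big).$$
Neither side changes under $q_i\mapsto q_i+8tk_i$ with $t\ge0$. We may therefore assume $(q_1,k)=1$, and hence $(q_1,q_2)=1$. Now $k\equiv k_1q_2\pmod{q_1}$ and $k\equiv-k_2q_1\pmod{q_2}$, so reciprocity turns the left side into $\bar\epsilon_{q_1q_2}(k/q_1q_2)$. The claim follows from $q_2\equiv yq_1\pmod k$. Also $q_1q_2\equiv n_1n_2\pmod8$, since $g$ is odd.

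*The phase.* Apply Poisson summation in $F_1$. Shifting $x_i$ by $j_iq_i$ changes the frequency by $j_1k_1-j_2k_2$. Since $k_1$ and $k_2$ are coprime, we may keep only the zero frequency and let $(x_1,x_2)$ run over $\mathbb Z^2/\mathbb Z(s_2,s_1)$.

Put $h=s_1t_1-s_2t_2$. The integral over $a,b$ gives $AB$ times the stated value of $\hat w$ times $e((s_1t_1^3-s_2t_2^3)/n_1n_2)$. We have
$$t_1=(h-s_2gz)/k,\qquad t_2=(h-s_1gz)/k.$$
Thus summing over $r,x_1,x_2$ amounts to summing over $z\bmod k$ and $h\equiv k_2zn_1\pmod k$. Expanding the cubes gives
$$\frac{s_1t_1^3-s_2t_2^3}{n_1n_2}=\frac{h^3}{k^2n_1n_2}+\frac{-3k_1k_2z^2h+k_1k_2^2z^3n_1+k_1^2k_2z^3n_2}{k^2}.$$
With $x=k_2z$, the last term is the phase of $\psi_{x,y}$. ∎

Theorem 3 will follow once we show that $\mathcal T\ll X^{-\delta}$.

## 3. A character sum over binary quadratic forms

**Proposition 5.** *There is an absolute $\varepsilon_0>0$ with the following property. Let $\ell>1$ be odd and squarefree, and put $Z=\ell^{\varepsilon_0}$. Let $D_0$ and $q$ be integers coprime to $\ell$, with $0<|D_0|\le Z$ and $1\le q\le Z$. Let $\Pi$ be a function on $\mathbb Z^3$ of period $q$ with $|\Pi|\le1$. Let $W$ be smooth and supported in $[-Z\ell^{3/2},Z\ell^{3/2}]^3$, with derivatives of each order $\nu\ge0$ bounded by $O_\nu((Z\ell^{-3/2})^\nu)$. Then*
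$$\sum_{b^2-ac=D_0\ell^3}\Big(\frac b\ell\Big)\Pi(a,b,c)W(a,b,c)\ll\ell^{3/2-\varepsilon_0}.$$

*Proof.* All exponents $O(1)$ below are independent of $\varepsilon_0$. Call a function *flat* if its derivatives of each order $\nu\ge0$ are $\ll_\nu Z^{O(\nu+1)}\ell^{-\nu/2}$. Put $U=Z^2\ell^{1/2}$ and $D=D_0\ell$. Note that $D$ is not a square.

**Step 1: parametrization.** Only triples with $(abc,\ell)=1$ contribute. To such a triple attach the form $T(u)=cu_1^2-2bu_1u_2+au_2^2$ and the index-$\ell$ lattice
$$\Gamma_T=\{u\in\mathbb Z^2:au_2\equiv bu_1\pmod\ell\}.$$
Since $aT(u)=(au_2-bu_1)^2-D\ell^2u_1^2$, the bilinear form of $T$ is divisible by $\ell^2$ on $\Gamma_T$.

Let $g$ be a matrix of determinant $\ell$ whose columns $u,v$ are a basis of $\Gamma_T$. Then $\mathcal R=\ell^{-2}T\circ g$ is a form $R_1s^2+2R_2st+R_3t^2$ with $R_i\in\mathbb Z$ and $R_2^2-R_1R_3=D$. With $z_i=(v_i,-u_i)$ we have
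$$a=\mathcal R(z_1),\quad b=\mathcal R(z_1,z_2),\quad c=\mathcal R(z_2),\qquad u_2z_1-u_1z_2=(-\ell,0).\tag{4}$$
Conversely, any such $\mathcal R$ and any integral $g$ of determinant $\ell$ define by (4) a triple with $b^2-ac=D\ell^2$. If $(b,\ell)=1$, the columns of $g$ are a basis of its lattice.

By the divisor bound, for $1\le H\le\ell$ there are $O(H\ell^\varepsilon)$ forms $\mathcal R$ with $|R_2|\le H$.

**Step 2: unfolding.** Suppose $\Gamma_T$ has no basis with entries at most $U$ in size. A reduced basis then has $|u||v|\ll\ell$ and $|u|\ll\ell^{1/2}Z^{-2}$, so $R_2\ll Z\ell^{1/2}$. A vector $u$ of content $d$ is a basis vector of at most $d$ lattices of index $\ell$. Hence there are $O(\ell Z^{-4}\log\ell)$ such lattices, and $O(\ell^{3/2}/Z)$ such triples. This is acceptable.

Choose a smooth compactly supported $\phi_0\ge0$ on $M_2(\mathbb R)$ that equals $1$ on matrices with entries in $[-1,1]$. Choose a smooth $\psi$ on $\mathbb R$ with $\psi(t)=1/t$ for $t\ge1$. Put
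$$\phi(g)=\phi_0(g/U)\,\psi\Big(\sum_{\gamma\in SL_2(\mathbb Z)}\phi_0(g\gamma/U)\Big).$$
This is flat for $\det g\asymp\ell$, because only $\gamma$ with entries $O(Z^4)$ occur. The sum $\sum_\gamma\phi(g\gamma)$ is bounded, and equals $1$ except for the lattices just discarded.

Insert this sum and use Step 1. Only $O(Z^6\ell^{1/2})$ forms $\mathcal R$ occur. So it suffices to prove, for each of them, that
$$\sum_{\det g=\ell}\Big(\frac b\ell\Big)\Pi(a,b,c)W_1(g)\ll\ell Z^{-7},\tag{5}$$
where $W_1$ is flat, $O(1)$, and supported on matrices with entries $O(U)$.

**Step 3: the symbol.** For $p\mid\ell$, the form $\mathcal R$ is congruent modulo $p$ to a constant $e_p$ times the square of a nonzero linear form. We may assume $p\nmid e_p$, since otherwise the sum vanishes. If $p\nmid(u_1,u_2)$, then (4) gives
$$\Big(\frac bp\Big)=\Big(\frac{e_pu_1u_2}p\Big)1_{p\nmid a}.$$
Put $d=(u_1,u_2)$ and $\ell'=\ell/d$. Then, with a sign depending only on $\mathcal R$ and $d$,
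$$\Big(\frac b\ell\Big)=\pm\Big(\frac bd\Big)\Big(\frac{u_1u_2}{\ell'}\Big)\sum_{d'\mid(\ell',a)}\mu(d').$$
In each nonzero term of this expansion, $z_1$ and $z_2$ are primitive.

We use two counting facts. A primitive vector $z$ with $|z|\ll U$ has $O(U/|z|)$ partners of size $O(U)$ giving a prescribed determinant. A lattice of index $d'$ contains $O(1+t^2/d')$ primitive vectors of length at most $t$. These give the following bounds.

* For fixed $d$ there are $O(U^2/d)$ matrices. Here take $z=u/d$.
* For fixed $d'$ there are $O(U+U^2/d')$ matrices, since $d'\mid a$ confines $z_1$ to a lattice of index $d'$.
* There are $O(U^2Z^{-12}\log\ell)$ matrices with $\min|u_i|\le2UZ^{-12}$. Here take $z=z_i$.

So in proving (5) we may assume $d,d'\le Z^{12}$, and insert flat cutoffs ensuring $|u_i|\ge UZ^{-12}$.

**Step 4: cancellation.** Fix $d,d'$ and replace $u$ by $du$. Fix the signs of $u_1,u_2$ and the classes of $u,v$ modulo $q_0=qdd'$. We are left with $Z^{O(1)}$ sums
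$$\sum_{(u_1,u_2)=1}\Big(\frac{u_1u_2}{\ell'}\Big)\sum_{\substack{v\equiv v^*\ (q_0)\\u_1v_2-u_2v_1=\ell'}}W_2(u,v),\tag{6}$$
where $u$ lies in a fixed class, $0\le v_i^*<q_0$, and $W_2$ is flat.

We may assume that $\ell''=(\ell'-u_1v_2^*+u_2v_1^*)/q_0$ is an integer. The inner sum then runs over $v_1\equiv v_1^*-q_0\ell''\bar u_2\pmod{q_0u_1}$. By Poisson summation it equals
$$\sum_{|h|\le Z^{O(1)}}e\Big(-\frac{h\ell''\bar u_2}{u_1}\Big)W_h^*(u_1,u_2)+O(\ell^{-10}),$$
with each $W_h^*$ flat.

Write $q_0=q_1q_2$, where $q_2$ is the part of $q_0$ composed of primes dividing $u_2$. This factorization depends only on the class of $u$, and $(q_1u_1,q_2u_2)=1$. We have
$$\frac{\ell''\bar u_2}{u_1}\equiv\frac{\ell'\,\overline{q_2u_2}}{q_1u_1}-\frac{v_2^*\,\overline{q_2u_2}}{q_1}+\frac{v_1^*\bar q_2}{q_1u_1}\pmod1.$$
The second term is constant on the class, and the third depends only on $u_1$. Separate the variables in $W_h^*$ by Fourier inversion. By (2), the terms with $h\ne0$ contribute
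$$\ll Z^{O(1)}\ell^{1/2+3/8+11/96}=Z^{O(1)}\ell^{95/96}.$$

For $h=0$, fix $u_2$ and remove the coprimality condition by Möbius inversion. Then $u_1$ runs over progressions whose difference is divisible by $d'$ and coprime to $\ell'/d'$. Burgess's bound modulo $\ell'/d'$ and partial summation give a total of
$$\ll Z^{O(1)}\ell^{1/2+1/4+3/16}=Z^{O(1)}\ell^{15/16}.$$

Thus (6) is $\ll Z^{O(1)}\ell^{95/96}$, and (5) follows for small $\varepsilon_0$. ∎

## 4. Proof of Theorem 3

Write $S\preceq S'$ for $|S|\ll_\delta X^{C\delta}S'$, with $C$ independent of $\delta$. Terms are *negligible* if they contribute $O(X^{-10})$ in total.

### 4.1. The dual sum

In $\mathcal T$, open the two divisor sums, and fix the divisors $d_1,d_2$ and the class of $k$. The factor
$$\sigma_k(n_1n_2)\,1_{(n_1n_2,6)=1}\,1_{d_1\mid n_1}\,1_{d_2\mid n_2}$$
has period $Q=24d_1d_2\preceq1$. Expand it in the characters $e((u_1n_1+u_2n_2)/Q)$, and localize smoothly to $n_i\in[N_i/2,2N_i]$, where $1\le N_i\preceq X^{1/2}$. This splits $\mathcal T$ into $\preceq1$ pieces.

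Put $P=N_1N_2$. The support of $\hat w$ gives
$$|h|\le4P/A,\qquad|k|\le K:=4P/B\preceq\min(N_1,N_2).\tag{7}$$
By Poisson summation over $\Lambda_{x,y}$, each piece has the form
$$P^{-1/2}\sum_k\sum_{\mathbf m\in\mathbb Z^3}\omega_k(\mathbf m)I_k(l,\mu_1,\mu_2),\qquad\mu_i=Qm_i+u_ik^2.\tag{8}$$
Here $\omega_k(\mathbf m)$ is the sum of $(y/k')$ over the solutions $(x,y)$ of (3). Writing $\Phi(v)=h^3/(n_1n_2)$, the integral is
$$I_k=\frac1{k^2P}\int_{\mathbb R^3} V_1(n_1)V_2(n_2)\,\hat w\Big(\frac{Ah}{n_1n_2},\frac{Bk}{n_1n_2}\Big)e\Big(\frac{\Phi(v)-lh+(\mu_1n_1+\mu_2n_2)/Q}{k^2}\Big)dv.$$
The localized weights $V_i$ satisfy the same derivative bounds as $V$.

### 4.2. The arithmetic factor

Let $r_k(\mathbf m)$ be the number of solutions $(x,y)$ of (3). Both $r_k$ and $\omega_k$ are multiplicative in $|k|$, and they depend only on $\mathbf m\bmod k^2$. For $l\ne0$ put
$$\varrho(k,l)=\prod_{p\mid(k,l),\ p^3\mid kl}p^{\,v_p(l)/4+\min(v_p(k),\,3v_p(l)/2)}.$$

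**Lemma 6.**

(a) *If $r_k(\mathbf m)>0$, then $k^2\mid l^3-27m_1m_2$. Hence there is an integer $j$ with*
$$Q^2l^3-27\mu_1\mu_2=jk^2.\tag{9}$$

(b) *If $(k,6l)=1$ and $k^2\mid l^3-27m_1m_2$, then $\omega_k(\mathbf m)=(3l/|k|)$.*

(c) *For $k=p^\kappa$ and given $y$, at most $3p^{\min(\lfloor\kappa/3\rfloor,\,v_p(3l)/4)}$ values of $x$ solve (3).*

(d) *If $l\ne0$, then $r_k(\mathbf m)\ll\tau(k)^2Q^2(1+|j|)^2\varrho(k,l)$.*

*Proof.* (a) Write $\mathbf m=(3x^2\bar y,x^3\bar y,x^3\bar y^2)+k(\beta_0,\beta_1,\beta_2)$. By (3), $k$ divides $\beta_0x-\beta_1-\beta_2y$. Therefore
$$l^3-27m_1m_2\equiv27x^3\bar y^2k(\beta_0x-\beta_1-\beta_2y)\equiv0\pmod{k^2}.$$

(b) The conditions (3) imply $lx\equiv3m_1$ and $ly\equiv3x^2\pmod k$. So there is at most one solution whenever $(k,l)=1$. Under the stated hypotheses, $x=3m_1\bar l$ and $y=3x^2\bar l$ give a solution.

(c) Let $\rho_1,\rho_2,\rho_3\in\overline{\mathbb Q}_p$ be the roots of the cubic in (3), viewed as a polynomial in $x$. Put $\delta_i=x-\rho_i$. Then
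$$v_p(\delta_1\delta_2\delta_3)\ge2\kappa,\qquad\sum_i\delta_i^2-\sum_{i<i'}\delta_i\delta_{i'}=3ly.$$
Some $\delta_i$ therefore has valuation at most $v_p(3l)/2$. Hence some $\delta_i$ has valuation at least $\max(2\kappa/3,\ \kappa-v_p(3l)/4)$. Counting the residues this close to one of three roots proves (c).

(d) Let $p^\kappa\Vert k$. We may assume $p\mid l$. Since $m_2y\equiv m_1\pmod{p^\kappa}$, there are at most $(m_2,p^\kappa)$ values of $y$. This gcd also divides $m_1$, so its square divides $l^3$ by (a). Together with (c), this handles the primes with $p^3\mid kl$.

Now let $p\Vert k$, $p\Vert l$ and $p\nmid Q$. Then $p$ divides $x,m_1,m_2$, and $p^2\mid m_1+m_2y$. Two solutions would force $p^2\mid m_1$ and $p^2\mid m_2$. By (9), we would then have $j\ne0$ and $p\mid j$. At such primes, and at the remaining primes dividing $Q$, use the trivial bound $p^2$. ∎

We also have
$$\sum_{0<|k|\le K'}\ \sum_{0<|l|\le L'}\varrho(k,l)^{11/10}\ll K'L'.\tag{10}$$
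Indeed, summing over the parts of $k$ and $l$ at the primes occurring in $\varrho$ bounds the left side by
$$4K'L'\prod_p\Big(1+\sum_{\substack{\kappa,\lambda\ge1\\\kappa+\lambda\ge3}}p^{\frac{11}{10}(\lambda/4+\min(\kappa,3\lambda/2))-\kappa-\lambda}\Big),$$
and each factor is $1+O(p^{-43/40})$.

### 4.3. The integral

**Lemma 7.** *Put $L_k=(k^4/P)^{1/3}$ and $\mathcal L=|l|+L_k$. Apart from negligible terms, the terms of (8) satisfy*
$$I_k\preceq\mathcal L^{-1},\qquad\mathcal L\preceq P/A^2,\qquad\mu_i\preceq\mathcal L^{3/2}P^{1/2}/N_i,\qquad j\preceq\mathcal L^{3/2}P^{-1/2}.$$
*In particular $l\preceq X^{1/3}$, $\mu_i\preceq X^{1/2}$ and $j\preceq1$. For each $(k,l)$ there are $\preceq1$ such pairs $(\mu_1,\mu_2)$ with $r_k(\mathbf m)>0$.*

*Proof.* Put $H_k=(k^2P)^{1/3}$. Split the integral smoothly into a piece $|h|\ll H$ with $H=H_k$, and dyadic pieces $|h|\asymp H$ with $H_k<H\ll P/A$. For each piece set
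$$\Omega=(H/H_k)^3,\qquad L'=H^2/P=\Omega^{2/3}L_k,\qquad M_i=L'^{3/2}P^{1/2}/N_i.$$
After scaling $(h,n_1,n_2)$ by $(H,N_1,N_2)$, the piece becomes
$$\frac\Omega{L'}\int\mathcal A(v)\,e\big(\Omega(\Phi(v)-\theta\cdot v)\big)\,dv,\qquad\theta=(\theta_0,\theta_1,\theta_2)=\Big(\frac l{L'},\frac{-\mu_1}{QM_1},\frac{-\mu_2}{QM_2}\Big).$$
The amplitude $\mathcal A$ has bounded support, and its derivatives of order $\nu$ are $O(X^{\delta\nu})$.

On a dyadic piece, the Hessian of $\Phi$ in $(n_1,n_2)$ is uniformly definite. Stationary phase [St, Ch. VIII] shows that the integral is $\preceq\Omega^{-1}$. On the first piece this bound is trivial, since $\Omega=1$.

Integration by parts makes a piece negligible unless $|\theta|\preceq1$. It is also negligible unless $|\theta_0|\gg1$ or $\Omega\preceq1$, because $\partial_h\Phi\asymp1$ on the dyadic pieces. Hence $\mathcal L\preceq L'\preceq\mathcal L$, and the first three bounds follow.

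The polynomial $D(\theta)=\theta_0^3-27\theta_1\theta_2$ satisfies $D(\nabla\Phi)=0$ identically. So the operator $D(\nabla/2\pi i\Omega)$ sends $\mathcal A\,e(\Omega\Phi)$ to $X^{3\delta}\Omega^{-1}\mathcal A_1e(\Omega\Phi)$, where $\mathcal A_1$ is an amplitude of the same kind. On the Fourier side this operator is multiplication by $D(\theta)$. Iterating shows that the piece is negligible unless
$$\Omega D(\theta)=jP^{1/2}Q^{-2}L'^{-3/2}\preceq1.$$
This is the fourth bound.

If $\mu_1\mu_2\ne0$, the last assertion follows from (9) and the divisor bound. If $\mu_1\mu_2=0$, then $|l|^3\le|j|k^2\preceq(\mathcal LL_k)^{3/2}$, so $\mathcal L\preceq L_k$. By (7), this gives $\mu_i\preceq k^2/N_i\preceq|k|$. Since $\mu_1\equiv y\mu_2\pmod k$, both $\mu_i$ are multiples of $k$, which leaves $\preceq1$ choices. ∎

### 4.4. The terms with $l=0$

Here $\mathcal L=L_k$, so $\mu_i\preceq|k|$ and $P^{-1/2}I_k\preceq P^{-1/6}|k|^{-4/3}$. Let $t(k)$ be the largest integer whose cube divides $k$. By Lemma 6(c), each $y$ admits $\preceq t(k)$ values of $x$.

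Suppose first that $(\mu_1,\mu_2)\ne(0,0)$. Let $k_*\gg|k|^{3/2}$ be the least positive integer with $k^3\mid27k_*^2$. Since $k\mid3x^2$, the last condition in (3) gives $k_*\mid\mu_1+\mu_2y$. If $\mu_2\ne0$, this allows at most $1+|k\mu_2|/k_*\preceq|k|^{1/2}$ values of $y$. If $\mu_2=0$, it forces $k\preceq1$. In both cases $\omega_k\preceq|k|^{1/2}t(k)$. As $t(k)$ is bounded on average, these terms contribute $\preceq P^{-1/6}K^{1/6}$.

Now suppose $\mu_1=\mu_2=0$. At primes $p\nmid Q$, the conditions (3) do not involve $y$. So $\omega_k=0$ unless $|k|=k_0s^2$ with $k_0$ a squarefree divisor of $Q$. In that case $\omega_k\preceq|k|s_2^{2/3}$, where $s_2$ is the squarefull part of $s$. Since $\sum_{s\le S}s_2^{2/3}\ll S^{7/6}$, these terms contribute $\preceq P^{-1/6}K^{1/4}$.

The total for $l=0$ is therefore $\preceq P^{1/12}X^{-1/8}\preceq X^{-1/24}$.

### 4.5. The terms with $l\ne0$

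Put $Y=X^{\sqrt\delta}$. By Lemmas 6 and 7 and (10), the terms with $|k|\le2X^{1/2}/Y$ contribute, in absolute value,
$$\preceq P^{-1/2}\min(K,X^{1/2}/Y)\ll Y^{-1/2}.$$
So we may insert a smooth cutoff ensuring $|k|\ge X^{1/2}/Y$. Then $P\gg X/Y$ and $P^{-1/2}I_k\preceq Y^{3/2}X^{-5/6}$. By (10) and Hölder's inequality,
$$\text{any set of }\preceq X^{5/6}Y^{-22}\text{ pairs }(k,l)\text{ contributes }\preceq Y^{-1/2}.\tag{11}$$

Fix $j$, and put $J=\max(1,|j|)$. Call a prime *special* if it divides $QJ\cdot(k,l)$ or if its square divides $l$. Write $k=k_0k_1$ and $l=l_0\ell$, where $k_0,l_0$ contain the signs and all powers of special primes.

Every prime dividing $k_0l_0$ exactly once divides $QJ$. Hence the sum of $|k_0l_0|^{-3/4}$ over all possible pairs $(k_0,l_0)$ is $\preceq1$. By (11), we may assume
$$|k_0l_0|\le Y^{88},\qquad|l|\ge X^{1/3}Y^{-22}.$$

Fix $k_0$ and $l$. Then $\ell$ is squarefree and coprime to $QJk_0l_0$, and $k_1$ runs over positive integers coprime to $QJl$. When (9) holds, Lemma 6(b) gives $\omega_k=\omega_{k_0}\cdot(3l/k_1)$.

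Restore the negligible terms, and truncate the $\mu_i$ smoothly at $X^{1/2+O(\delta)}$. By reciprocity, the remaining sum is
$$\sum_{\substack{k_1,\mu_1,\mu_2\\ \text{satisfying (9)}}}\Big(\frac{k_1}\ell\Big)\Pi_0(k_1,\mu_1,\mu_2)\,W_0(k_1,\mu_1,\mu_2),\tag{12}$$
with $\Pi_0$ and $W_0$ as follows.

* The factor $\Pi_0$ has period $QJk_0^2|l_0|$ and size at most $k_0^2$. It includes $\omega_{k_0}$, the class of $k$, the condition $(k_1,QJl_0)=1$, and the conditions $\mu_i\equiv u_ik^2\pmod Q$.
* The weight $W_0$ is $P^{-1/2}I_k$ times the cutoffs. Every term in the phase of $I_k$ is now $\ll Y^{O(1)}$. So the derivatives of $W_0$ of order $\nu$ are $\ll Y^{O(\nu+1)}X^{-5/6-\nu/2}$.

If $j=0$, there are $\preceq1$ pairs $(\mu_1,\mu_2)$, and (9) does not involve $k_1$. The Pólya–Vinogradov inequality bounds (12) by $Y^{O(1)}X^{-5/6}\ell^{1/2}$.

If $j\ne0$, the triple $(a,b,c)=(-27j\mu_1,\,jk,\,\mu_2)$ satisfies
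$$b^2-ac=jQ^2l_0^3\,\ell^3.$$
For small $\delta$, Proposition 5 applies and bounds (12) by $Y^{O(1)}X^{-5/6}\ell^{3/2-\varepsilon_0}$.

Summing over $j,k_0,l$ and over all the pieces gives
$$\mathcal T\preceq X^{-1/24}+Y^{-1/2}+Y^{O(1)}X^{-\varepsilon_0/3}.$$
This is $O(X^{-\delta})$ if $\delta$ is small enough, which proves Theorem 3. ∎

## 5. From the mean square to the zeros

**Proposition 8.** *There are absolute constants $c_1>0$, $K$ and $R_0$ with the following property. Let $|t_0|\le X^{c_1}$, and let $R$ be an integer with $R_0\le R\le c_1\log X$. For all but $O(e^{-c_1R}X^{5/6})$ curves in $\mathcal E(X)$, there are $O(R)$ zeros of $L(s,E)$ with*
$$\beta\ge1/2,\qquad|\gamma-t_0|\le R/\log X,$$
*and all of them satisfy $\beta\le1/2+KR/\log X$.*

Fix $\delta$ as in Theorem 3, and put
$$\eta=\min(\delta/4,1/200),\qquad Y=X^\eta,\qquad N=X^{1/2+\delta/2},\qquad\alpha=R/\log X.$$
We regard all Dirichlet series as functions of $z=x+iy$ through
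$$s=\tfrac12+it_0+\alpha z.$$
Write $c(n)=c_f(n)$. We shall choose large constants $C_0,C_1,K$ in that order, and then take $c_1\le\min(\eta/2,\,1/(2K))$. We repeatedly use the following consequence of Mertens' estimates:
$$\sum_p p^{-1-\alpha}\min(1,\alpha|z|\log p)\ll\log(2+|z|).\tag{13}$$

### 5.1. Sieve weights

Let $m=C_0R$, with $C_0$ an integer. Let $T_j$ be independent uniform random variables on $[0,1]$, and put
$$T=\Big(1+\sum_{j>m}\frac m{j^2}T_j\Big)\log Y,\qquad\lambda_d=\mu(d)\,\mathbb P(T>\log d),\qquad\theta(n)=\sum_{d\mid n}\lambda_d.$$
Then $\lambda_d=0$ for $d>Y^2$. Also $\theta(1)=1$, and $\theta(n)=0$ for $1<n\le Y$.

Let $\kappa(\zeta)=\mathbb E\,e^{\alpha\zeta T}$. For $\Re u\ge0$ we have $|\mathbb E\,e^{uT_j}|\le e^{\Re u}\min(1,2/|u|)$. So each $j>m$ with $6j^2\le m\eta R|\zeta|$ gains a factor $1/3$, and
$$|\kappa(\zeta)|\le\exp\big(2C_0R-(C_0\eta/6)^{1/2}R|\zeta|^{1/2}\big)\qquad(\Re\zeta=1).\tag{14}$$
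Perron's formula gives
$$\theta(n)=\frac1{2\pi i}\int_{(1)}\prod_{p\mid n}(1-p^{-\alpha\zeta})\,\kappa(\zeta)\frac{d\zeta}\zeta.\tag{15}$$
By (13), $\sum_n n^{-1-2\alpha}\prod_{p\mid n}|1-p^{-\alpha\zeta}|^2\le(2+|\zeta|)^{O(1)}$. Minkowski's inequality and (14) then give
$$\sum_n\theta(n)^2n^{-1-2\alpha}\le e^{O(R)}.\tag{16}$$

Fix a smooth $V_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$G=\sum_{(n,6)=1}\frac{\theta(n)c(n)}{n^s},\qquad G_1=\sum_{(n,6)=1}\frac{\theta(n)c(n)}{n^s}V_0\Big(\frac nN\Big),\qquad P=-\sum_{5\le p\le Y^2}\frac{c(p)}{p^s}.$$
The infinite series $G$ will be used only where it converges absolutely.

### 5.2. The exceptional curves

**Lemma 9.** *All but $O(e^{-c_1R}X^{5/6})$ curves in $\mathcal E(X)$ satisfy the following three conditions.*

(I) *The squarefull part of $\Delta$ is at most $e^R$.*

(II) *$|P(z)-P(1)|\le4R|z|^{1/2}$ for $x\ge1$.*

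(III) *$|G_1(z)|\le e^{O(R)}|z|^{O(1)}$ for $x\ge2$.*

*Proof.* (I) If this fails, then $d^2\mid\Delta$ for some $d>e^{R/3}$. Discard the $O(B)$ curves with $a=0$. For given $a$, there are $O(d^\varepsilon(a^3,d^2)^{1/2})$ admissible classes $b\bmod d^2$. Summing over $a\neq0$ shows that each $d$ accounts for $O(Ad^{1/3+\varepsilon}(1+B/d^2))$ curves. The range $d\le X^{1/3}$ therefore gives $O(ABe^{-R/6}+X^{7/9+\varepsilon})$ curves.

If $d>X^{1/3}$, then $nd^2-27b^2=4a^3$ with $0<|n|\ll X^{1/3}$. For given $a$ and $n$, this binary quadratic equation has $O(X^\varepsilon)$ solutions of size $O(X)$. This gives $O(X^{2/3+\varepsilon})$ further curves.

(II) Let $P_j$ be the part of $P$ with $j-1<\alpha\log p\le j$. Only $j\le R/50$ occur. Put
$$D_j(z)=z^{-1/2}(P_j(z)-P_j(1)),\qquad\nu=\lfloor R/(10j)\rfloor\ge5.$$
A product of $2\nu$ primes from $P_j$ is at most $X^{1/5}$. By the support of $\hat w$, the $w$-weighted average of a function of $(a,b)$ with such a period is exactly its mean over a period.

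Over a period, the numbers $c(p)$ are independent, of mean zero, and bounded by $2$. Khintchine's inequality for bounded variables and (13) therefore give
$$\frac1{AB}\sum_E|D_j(z)|^{2\nu}\ll\Big(C\nu e^{-j}\,\frac{\log(2+|z|)}{|z|}\Big)^\nu\qquad(x=1/2).$$
The function $D_j^{2\nu}$ is bounded and holomorphic for $x\ge1/2$. Its Poisson integral gives
$$\sup_{x\ge1}|D_j|^{2\nu}\ll\int_{\mathbb R}|D_j(1/2+iy)|^{2\nu}dy.$$
By Markov's inequality, the proportion of curves with $\sup_{x\ge1}|D_j|>Re^{-j/4}$ is
$$\ll(C'\nu R^{-2})^\nu e^{-j\nu/2}\le e^{-R/40}$$
for $R\ge R_0$. Summing over $j$ proves (II).

(III) For $x=1$ and $|y|\le X^\delta/2$, Theorem 3 and (16) give $\sum_E|G_1(z)|^2\le e^{O(R)}AB$. For larger $|y|$ we have trivially $|G_1|\ll X\ll|z|^{1/\delta}$. So, outside a proportion $O(e^{-R})$ of the curves, the $L^2$ norm of $G_1(z)z^{-1-1/\delta}$ on the line $x=1$ is at most $e^{O(R)}$. Cauchy's formula now gives (III). ∎

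For the rest of §5, fix a curve satisfying (I)–(III).

### 5.3. An approximation to $L$

Let $L_p$ be the Euler factor of $L$, and for $p\ge5$ put $S_p=\sum_{\nu\ge0}c(p^\nu)p^{-\nu s}$.

Let $\nu\ge2$. In (1) with $q=p^\nu$, only residues $u$ with $p^{\lfloor\nu/2\rfloor}\mid f'(u)$ and $p^{\nu-1}\mid f(u)$ contribute. Hence $c(p^\nu)=0$ for $\nu\ge2v_p(\Delta)+2$. If $p\Vert\Delta$, then $f$ has one double root modulo $p$, and $p\Vert f(u)$ for every lift $u$ of it. This gives $c(p^2)=-1$ and $c(p^3)=0$. Therefore, for $\Re s\ge1/2$,
$$S_p=L_p^{-1}-p^{-2s}\quad\text{if }p^2\nmid\Delta,\qquad|S_p-1|\le p^{2v_p(\Delta)}\quad\text{if }p^2\mid\Delta.\tag{17}$$
By (I), every prime with $p^2\mid\Delta$ is at most $Y$.

Let $G_0$ be the part of $G$ supported on integers with no prime factor above $Y^2$. It is a finite sum. Since $\theta(n)$ ignores prime factors above $Y^2$, we have
$$LG=UG_0,\qquad\text{where}\quad U=\prod_{p\le Y^2}L_p\prod_{p>Y^2}(1-p^{-2s}L_p).\tag{18}$$
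The function $U$ is holomorphic and nonzero for $x>0$. There $\log U=P+\sum_p b_pp^{-2s}+O(1)$, with $|b_p|\le1$. So (II) and (13) give
$$\log U(z)-\log U(1)\ll R|z|^{1/2}\qquad(x\ge1).\tag{19}$$
Taking $z=2/\alpha$ shows that $\log U(1)\ll\log X$.

By (15),
$$G_0=\frac1{2\pi i}\int_{(1)}\prod_{5\le p\le Y^2}\big(1+(1-p^{-\alpha\zeta})(S_p-1)\big)\,\kappa(\zeta)\frac{d\zeta}\zeta.$$
The primes with $p^2\mid\Delta$ contribute at most $e^{O(R)}$ to the product, by (I) and (17). At the other primes use $|1+u|\le\exp(\Re u+|u|^2/2)$. For $x\ge1$, the product is then at most
$$\exp\big(\Re(P(z+\zeta)-P(z))+O(R+\log(2+|\zeta|))\big)\le\exp\big(O(R|z|^{1/2}+R|\zeta|^{1/2})\big),$$
with constants independent of $C_0$. If $C_0$ is large, (14) yields
$$|G_0(z)|\le\exp(O(R|z|^{1/2}))\qquad(x\ge1).\tag{20}$$

Now put $J=\lceil1/\eta\rceil$ and
$$M=G_0\sum_{i=0}^{J-1}(1-G_1)^i.$$
The Dirichlet polynomial $M-1$ is supported on $n>Y$. By (18), for large $x$,
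$$L-UM=L\Big((1-G_1)^J+(G_1-G)\sum_{i=0}^{J-1}(1-G_1)^i\Big).$$
Since $Y^J\ge N$, the Dirichlet series of $L-UM$ is supported on $n>N$.

### 5.4. The maximum principle

For $x\ge-K$, put $\rho(z)=\Re\sqrt{z+K}$. Then $\rho(z)\ge|z|^{1/2}/2$ for $x\ge0$. Also, $\rho$ varies by at most $\sqrt{2K}$ along horizontal segments in the strip $|x|\le K$. Write
$$\|\varphi\|_x=\sup_y|\varphi(x+iy)|\,e^{-C_1R\rho(x+iy)},\qquad L^*=\frac L{U(1)},\qquad F^*=\frac{UM}{U(1)}.$$
By (III), (19) and (20), we can choose $C_1$, independently of $K$, so that
$$\|F^*\|_x\le1,\qquad\|M-1\|_x\le1,\qquad\|U(1)/U\|_x\le1\qquad(x\ge2).\tag{21}$$

Suppose that $\varphi$ is holomorphic of order at most $1/2$ in $x\ge2$, and that for large $x$ it is an absolutely convergent Dirichlet series supported on $n>n_0$. The Phragmén–Lindelöf principle, applied to $\varphi(z)\,n_0^{\alpha z}e^{-C_1R\sqrt{z+K}}$, gives
$$\|\varphi\|_x\le n_0^{-\alpha(x-2)}\|\varphi\|_2\qquad(x\ge2).\tag{22}$$

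Let $\mathfrak m=\max(1,\|L^*\|_K)$, which is finite by the convexity bound. We claim that $\mathfrak m\le2$.

For $|y|\le\log^3X$, the functional equation and Stirling's formula give
$$|L^*(-K+iy)|\ll X^{(1+2c_1)\alpha K}|L^*(K+iy)|.$$
For $|y|>\log^3X$, the weighted value of $L^*$ on the line $x=-K$ is at most $1$. This follows from the convexity bound and $\log U(1)\ll\log X$. Hence, if $K$ is large,
$$\|L^*\|_{-K}\le C\mathfrak m\,e^{(1+\delta/4)RK+C_1R\sqrt{2K}}\le\mathfrak m\,e^{(1+\delta/2)RK}.$$
The three-lines theorem gives
$$\|L^*\|_x\le\mathfrak m\,e^{(1/2+\delta/4)R(K-x)}\qquad(|x|\le K).\tag{23}$$

Apply (22) to $L^*-F^*$ with $n_0=N$. We have $N^\alpha=e^{(1/2+\delta/2)R}$, which beats the rate in (23). This is where $N$ must exceed the square root of the conductor. Using (21) and (23) on the line $x=2$, we get
$$\|L^*-F^*\|_x\le2\mathfrak m\,e^{-\delta R(x-2)/4}\qquad(x\ge K).\tag{24}$$
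At $x=K$, with $K$ large, this gives $\mathfrak m\le1+\mathfrak m/2$. The claim follows.

Next apply (22) to $M-1$ with $n_0=Y$, and combine it with (21) and (24). We obtain
$$\Big|\frac LU(z)-1\Big|\le5\exp\big(2C_1R\rho(z)-\eta R(x-2)\big)\qquad(x\ge K).$$
For $|y|\le1$ we have $\rho(z)\le\sqrt{3x}$, so the right side is at most $1/2$ if $K$ is large. Thus $L$ has no zeros with $x\ge K$ and $|y|\le1$. By (19), we also get $|L^*(K)|\ge e^{-O(R)}$.

By (21), (23) and (24), we have $|L^*|\le e^{O(R)}$ on the disc $|z-K|\le2K$. Jensen's formula shows that the disc $|z-K|\le3K/2$ contains $O(R)$ zeros. This disc contains the rectangle $0\le x\le K$, $|y|\le1$, and Proposition 8 follows. ∎

## 6. Proof of Theorems 1 and 2

Fix $|t_0|\le X^{c_1}$. Let $R_E$ be the least integer $R\in[R_0,c_1\log X]$ for which $E$ is not exceptional in Proposition 8. If there is no such integer, put $R_E=\log X$. With $c_2=c_1^2$, the proposition gives
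$$\#\{E\in\mathcal E(X):R_E>R\}\ll e^{-c_2R}X^{5/6}\qquad(R\ge0).\tag{25}$$

Let $I_0=\{t:|t-t_0|\le1/\log X\}$. Every curve satisfies $N_E(1/2,I_0)\ll R_E$. When $R_E=\log X$, this is the standard local bound for zeros [IK, Prop. 5.7]. Taking $t_0=0$ gives $r(E)\ll R_E$, so (25) proves Theorem 1.

Moreover, $N_E(\sigma,I_0)=0$ unless $KR_E\ge(\sigma-1/2)\log X$. Summing (25) over this range gives
$$\sum_{E\in\mathcal E(X)}N_E(\sigma,I_0)\ll X^{5/6-c_2(\sigma-1/2)/(2K)}.$$
Covering $I$ by $O(|I|\log X)$ intervals of the form $I_0$ proves Theorem 2. ∎
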